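\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\boldsymbol\delta}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
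\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Quasi-periodic solutions near Couette]{Quasi-periodic solutions and rigidity near Couette flow\\ for the 2D Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $s<3/2$ we show that each $H^s$ neighborhood of the Couette vorticity in $\T\times\R$ contains time quasi-periodic solutions of the 2D Euler equation with any prescribed number of frequencies, and time-periodic solutions which are not traveling waves. They are exact nonlinear superpositions of waves with different speeds, and the perturbation of the vorticity is Lipschitz and compactly supported. The exponent is sharp: for $s>3/2$, a solution that stays in a small $H^s$ neighborhood for all times is a stationary shear flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

We study an ideal incompressible fluid on the cylinder $\T\times\R$, where $\T=\R/2\pi\Z$. The Couette flow has velocity $(y,0)$ and vorticity $-1$. If the velocity is $(y,0)+u$ and the vorticity is $-1+\omega$, the Euler equation reads
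\begin{equation}\label{euler}
\pa_t\omega+y\pa_x\omega+u\cdot\nabla\omega=0,\qquad u=(-\pa_y\psi,\pa_x\psi),\qquad \psi=\tfrac1{4\pi}\log(\cosh y-\cos x)*\omega .
\end{equation}
We ask which recurrent motions can take place while $\omega$ stays small.

In high regularity the answer comes from inviscid damping. Bedrossian--Masmoudi \cite{BM} proved that small Gevrey perturbations relax to shear flows. See \cite{IJ} for the channel and \cite{DM} for the role of the Gevrey exponent.

In Sobolev spaces, Lin--Zeng \cite{LZ} found the threshold $s=3/2$. In the periodic channel they constructed non-shear steady states with $\omega$ small in $H^s$, $s<3/2$, and excluded small non-shear traveling waves when $s>3/2$. They pointed out that damping also requires the absence of time-periodic, quasi-periodic and other invariant structures. They settled this for the Vlasov--Poisson system \cite{LZ2} and left it open for the Euler equation. Castro--Lear \cite{CL} then constructed smooth traveling waves of \eqref{euler}, small in $H^s$ for $s<3/2$, whose speed is of order one. They extended the construction to the Taylor--Couette and Poiseuille flows \cite{CL2,CL3}. In the infinite channel, Franzoi--Masmoudi--Montalto \cite{FMM} obtained steady flows near Couette which are quasi-periodic in space, and Guo--Luo--Qin \cite{GLQ} determined the $W^{s,p}$ threshold for localized traveling waves; see also \cite{GL}. All the invariant structures in these works are stationary in a suitable frame.

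Recurrent Euler flows which are not stationary in any frame are known in other regimes. The gluing constructions of \cite{CF,EPT} require a background velocity which is locally constant, so their vorticity is not uniformly close to $-1$. KAM and Nash--Moser methods give periodic and quasi-periodic vortex patches \cite{BHM,HHR,FHM} and electron layers \cite{FR}. There the unknowns are finitely many interfaces, and a vorticity with a jump does not belong to $H^{1/2}$. A continuous vorticity has a continuum of level curves, and the linearized operator has continuous spectrum.

Our first result shows that any number of waves can nevertheless be superposed. Let $d\ge2$. We say that $c\in\R^d$ is \emph{admissible} if, for some $\gamma,\tau>0$,
\begin{equation}\label{dioph}
|k\cdot c|\ge\gamma|k|^{-\tau}\qquad\text{for all }k\in\Z^d\setminus\{0\}\text{ with }k_1+\dots+k_d=0 .
\end{equation}
Almost every $c$ is admissible. For $d=2$ the condition just says that $c_1\neq c_2$.

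\begin{theorem}\label{thmA}
Let $c\in\R^d$ be admissible, $0\le s<3/2$ and $\epsilon_*>0$. There is a compactly supported Lipschitz function $W:\T^d\times\R\to\R$ such that
\[
\omega(x,y,t)=W(x-c_1t,\dots,x-c_dt,y)
\]
solves \eqref{euler} and $\sup_{t\in\R}\|\omega(t)\|_{H^s(\T\times\R)}<\epsilon_*$. All the speeds are present: for each $j$ there is $\Phi\in C_c^\infty(\R)$ with
\begin{equation}\label{bohr}
\lim_{R\to\infty}\frac1R\int_0^R\!\!\int_{\T\times\R}\omega(x,y,t)\,e^{-i(x-c_jt)}\Phi(y)\,dx\,dy\,dt\ne0 .
\end{equation}
\end{theorem}

By \eqref{bohr}, these solutions are not traveling waves. If $c_1,\dots,c_d$ are rationally independent, they are quasi-periodic with exactly $d$ independent frequencies. If $d=2$ and $c_2=-c_1$, they are periodic with minimal period $2\pi/|c_1|$.

The second result shows that $3/2$ cannot be increased, and answers the question of Lin--Zeng on the cylinder. No recurrence is assumed.

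\begin{theorem}\label{thmB}
For every $s>3/2$ there is $\epsilon_0>0$ with the following property. If $\omega\in L^\infty(\R;L^1\cap H^s)$ solves \eqref{euler} and $\|\omega(t)\|_{H^s}\le\epsilon_0$ for all $t\in\R$, then $\omega$ is independent of $x$ and $t$.
\end{theorem}

The vorticity in Theorem \ref{thmA} is not $C^1$, and we do not know whether smooth solutions of this kind exist. We do not treat the endpoint $s=3/2$ or domains with walls.

\subsection{Sketch of the proof}
We start from the idea of \cite{CL}. A vorticity layer of height and width $\ep$ is small in $H^s$ for $s<3/2$, but it carries a linear wave. Moreover, the equation for the level curves has to hold only on the support of $\varpi'$, where $\varpi$ is the profile. So there is no critical layer if the particles in that support do not move at the speed of the wave.

We place one such layer at each height $y=c_j$. The interaction of the waves produces all the speeds $k\cdot c/(k_1+\dots+k_d)$, and these are dense in $\R$. We therefore take $\varpi'$ supported on a nowhere dense set of positive measure which avoids them. Staircase profiles of this type were proposed by Grad for the pressure of a plasma \cite{G}; see also \cite{BL,KH}. We build the profile so that its Hilbert transform is controlled at every resonant speed. The Rayleigh operators are then \emph{uniformly} invertible, except near the $d$ waves that we excite. As a result, a Neumann series in $H^{-1}$ handles the continuous spectrum, and no parameters have to be excluded.

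The remaining small divisors are treated by Newton's method with an approximate inverse, as in Zehnder \cite{Ze}. We use two known devices: the triangular form of the linearization in a frame adapted to an invariant curve \cite{LGJV}, and the approximate isotropy of an approximately invariant torus \cite{BB}.

Theorem \ref{thmB} follows from a positive commutator argument. The multiplier is of the ``ghost weight'' type used in \cite{Zi,BGM}. The new point is a trilinear estimate which absorbs the whole nonlinearity when $s>3/2$.

\subsection{Organization}
Section \ref{s:form} contains the equation for the level curves and the choice of the profile. Section \ref{s:newton} gives the abstract iteration, whose hypotheses are verified in Sections \ref{s:spaces} and \ref{s:linear}. Theorem \ref{thmA} is proved in Section \ref{s:main}. Theorem \ref{thmB} is proved in Section \ref{s:rigid}, which can be read independently. The proofs of two technical lemmas are in the Appendix.

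\section{Formulation of the problem}\label{s:form}

Until Section \ref{s:rigid} we fix an admissible $c$, an exponent $1<s<3/2$ (which is no loss of generality), and $\beta\in(2s-2,1)$. We also fix a compact interval $I$ containing every $[c_j-1,c_j+1]$.

\subsection{The equation for the level curves}
Write $\one=(1,\dots,1)$, $n(k)=k\cdot\one$ and $|k|=\sum|k_j|$, and let $e_j$ be the coordinate vectors. On functions of $(\theta,\alpha)\in\T^d\times\R$ we set
\[
D=\one\cdot\pa_\theta,\qquad T=-c\cdot\pa_\theta,\qquad L=T+\alpha D .
\]
After the substitution $\theta=\xi\one-ct$, these become $\pa_\xi$, $\pa_t$ and $\pa_t+\alpha\pa_\xi$. Let $\Pi$ be the average along the circles $\xi\mapsto\theta+\xi\one$, that is, the projection onto the Fourier modes with $n(k)=0$. A \emph{function of time} is a function $a(\theta)$ with $\Pi a=a$. The mean over $\T^d$ is denoted by $\langle\cdot\rangle$. The words even and odd refer to $\theta\mapsto-\theta$.

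Let $\varpi$ be Lipschitz, small and supported in $I$, and put
\[
\mu=\varpi',\qquad q=1+\varpi,\qquad K=\supp\mu .
\]
We identify $(x,y)$ with $x+iy$ and look for a vorticity of the form
\begin{equation}\label{levels}
\omega(Z,t)=-\varpi(\alpha),\qquad Z=\xi+X(\theta,\alpha)+iY(\theta,\alpha),\qquad\theta=\xi\one-ct .
\end{equation}
Here $(X,Y-\alpha)$ is smooth in $\theta$ and has a small Lipschitz constant. The restriction of $Z$ to any circle $\theta+\xi\one$ is then a bi-Lipschitz map of the cylinder. It determines a vorticity by \eqref{levels}, and hence a total velocity $V=y+u_1+iu_2$, which is $C^1$. With $Z_\xi=1+DX+iDY$ and $LZ=\alpha+LX+iLY$, the equation to be solved is
\begin{equation}\label{E}
E:=LZ-V\circ Z=0\qquad\text{on }\T^d\times K .
\end{equation}
Thus each level curve is labelled by the mean speed $\alpha$ of its particles.

If \eqref{E} holds, then $\omega$ solves \eqref{euler}. Indeed, the chain rule gives $\pa_t\omega+LZ\cdot\nabla\omega=0$ almost everywhere. We have $LZ=V$ where $\alpha\in K$, and $\nabla\omega=0$ elsewhere. Moreover, $(\theta,\alpha)\mapsto(\theta+X\one,Y)$ is a bi-Lipschitz map of $\T^d\times\R$. So $\omega=W(x\one-ct,y)$, where the Lipschitz function $W$ is defined by $W(\theta+X\one,Y)=-\varpi(\alpha)$.

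Equation \eqref{E} has the shear solution
\begin{equation}\label{shear}
X=0,\qquad Y=\alpha-\tfrac12\sgn*(\varpi/q).
\end{equation}
In fact, here $Y'=1/q$ and $u_1\circ Z=\frac12\sgn*(\varpi Y')$, so that $V\circ Z=\alpha$.

\subsection{The profile function}
The \emph{resonant speeds} are the numbers $v_k=k\cdot c/n(k)$, $n(k)\ne0$. Let $\cS_N=\{v_k:|k|\le N\}$ and $\cS=\bigcup_N\cS_N$. Applying \eqref{dioph} to the vector $n(l)k-n(k)l$, we find $\gamma_0,\tau_0>0$ such that
\begin{equation}\label{sep}
\#\cS_N\le(3N)^d,\qquad |v-v'|\ge\gamma_0N^{-\tau_0}\quad\text{for distinct }v,v'\in\cS_N .
\end{equation}
The same bounds hold for $(\cS_N-c_j)/\ep$ if $0<\ep\le1$. For a function $m$ on $\R$ define
\[
[m]=\sup_{0<|t|\le1}|t|^{-\beta}\|m(\cdot+t)-m\|_{L^1},\qquad\|m\|_B=\|m\|_{L^\infty}+[m],\qquad Hm(\zeta)=\int\frac{m(z)}{\zeta-z}\,dz .
\]
We evaluate $Hm$ only outside $\supp m$. The next lemma is proved in the Appendix.

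\begin{lemma}\label{perf}
Let $R>4$ and $P_0=(-3,3)\cup\{|z|>R\}$. Let $m_0$ be a real step function vanishing on $P_0$, and let $\eta>0$. Let $S_1\subset S_2\subset\cdots\subset\R$ satisfy \eqref{sep}. There is a real function $m$, supported in $\{2\le|z|\le R+1\}$, such that:
\begin{enumerate}
\item $\|m\|_{L^\infty}\le\|m_0\|_{L^\infty}$ and $\|m-m_0\|_{L^1}+[m-m_0]\le\eta$;
\item $\dist(S_N,\supp m)\ge\gamma_1N^{-\tau_1}$ for all $N$, with some $\gamma_1,\tau_1>0$;
\item for each $\zeta\in\bigcup S_N$, either $|Hm(\zeta)|\le\eta$, or $\zeta\in P_0$ and $|Hm(\zeta)-Hm_0(\zeta)|\le\eta$.
\end{enumerate}
\end{lemma}

The functions $1,1/z,1/z^2$ are linearly independent. Hence there is a step function $m_0$, compactly supported in $\R\setminus\{0\}$, with $\int m_0=0$, $Hm_0(0)=2$ and $(Hm_0)'(0)\ne0$. After a dilation we may assume that $m_0=0$ on $[-4,4]$, and that $|Hm_0-2|\le\frac12$ and $(Hm_0)'\neq0$ on $[-3,3]$. Take $R\ge6$ so large that $m_0=0$ and $|Hm_0|\le\frac12$ on $\{|z|\ge R\}$.

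We apply Lemma \ref{perf}, with $S_N=(\cS_N-c_j)/\ep$, to $m_0$ and to the indicator function of $[4,5]$. From the first resulting function we subtract an $O(\eta)$ multiple of the second, so that the integral vanishes. Then we multiply by a factor $1+O(\eta)$, so that the transform equals $2$ at the origin. For a fixed small $\eta$ this gives functions $m_j$, and constants $C,\eta_0>0$ independent of $\ep$, with
\begin{gather}
\supp m_j\subset\{2\le|z|\le C\},\qquad\textstyle\int m_j=0,\qquad\|m_j\|_B\le C,\label{m1}\\
Hm_j(0)=2,\qquad|(Hm_j)'|\ge\eta_0\ \text{ on }[-1,1],\label{m2}\\
|Hm_j|\le3\ \text{ on }(\cS-c_j)/\ep,\qquad|Hm_j-2|\ge\eta_0\ \text{ on }\big((\cS-c_j)/\ep\big)\setminus[-1,1].\label{m3}
\end{gather}

For small $\ep$ and $|\lambda-\one|\le\frac12$, our profile is
\[
\mu=\mu_\lambda=\sum_{j=1}^d\lambda_j\,m_j\Big(\frac{\alpha-c_j}\ep\Big),\qquad\varpi=\varpi_\lambda=\int_{-\infty}^\alpha\mu_\lambda .
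\]
The strengths $\lambda_j$ will be the bifurcation parameters. The set $K$ does not depend on $\lambda$, the profile is supported in $I$, and
\begin{equation}\label{sizes}
\|\mu\|_{L^\infty}\le C,\qquad|K|+\|\varpi\|_B\le C\ep,\qquad[\mu]\le C\ep^{1-\beta},\qquad\dist(v_k,K)\ge\ep\gamma_1|k|^{-\tau_1}.
\end{equation}
We write $Z_\lambda=\xi+iY_\lambda(\alpha)$ for the corresponding shear solution \eqref{shear}.

\section{Bifurcation with small divisors}\label{s:newton}

The inverse of $L$ loses derivatives, so the Crandall--Rabinowitz theorem is not available. We use the following standard form of Newton's method, compare \cite{Ze}.

\begin{lemma}\label{newton}
Let $\mathcal X_r,\mathcal Y_r$, $\frac12\le r\le1$, be scales of Banach spaces whose norms increase with $r$, and let $x^0\in\mathcal X_1$. Suppose that there are $\nu_0,C_0>0$ such that, for every $r$:
\begin{enumerate}
\item $\cE$ is a $C^2$ map from $\{\|x-x^0\|_r<\nu_0\}$ to $\mathcal Y_r$, with second derivative bounded by $C_0$;
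\item for $x$ in this ball and $\frac12\le r-\kappa<r$, there is $\hat x\in\mathcal X_{r-\kappa}$ with
\[
\|\hat x\|_{r-\kappa}\le C_0\kappa^{-C_0}\|\cE(x)\|_r,\qquad\|\cE(x)+d\cE(x)\hat x\|_{r-\kappa}\le C_0\kappa^{-C_0}\|\cE(x)\|_r^2 .
\]
\end{enumerate}
If $\|\cE(x^0)\|_1$ is small enough in terms of $\nu_0$ and $C_0$, then $\cE$ has a zero $x$ with $\|x-x^0\|_{1/2}\le C\|\cE(x^0)\|_1$, where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
Let $r_i=(1+2^{-i})/2$. Define $x^{i+1}=x^i+\hat x^i$, with $\hat x^i$ given by (2) for $r=r_i$ and $\kappa=r_i-r_{i+1}$. Put $t_i=\|\cE(x^i)\|_{r_i}$. As long as the iterates stay in the balls, Taylor's formula gives $\|\hat x^i\|_{r_{i+1}}\le\Theta^{i+1}t_i$ and $t_{i+1}\le\Theta^{i+1}t_i^2$, where $\Theta=\Theta(C_0)\geq1$. Hence $\Theta^{i+2}t_i\le(\Theta^2t_0)^{2^i}$. For small $t_0$ the steps add up to at most $2\Theta^2t_0<\nu_0$. This closes the induction and gives the limit.
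\end{proof}

\section{Functional setting and regularity}\label{s:spaces}

\subsection{The functional setting}
The space $B=\{\|f\|_B<\infty\}$ is a Banach algebra on which convolution with a finite measure is bounded. The space $B^1=\{f\in B:f'\in B\}$ is also a Banach algebra. So is the space $B^1(K)$ of restrictions to $K$, with the quotient norm. Let $B_I$ consist of the elements of $B$ supported in $I$. It contains the $H^1$ functions supported in $I$.

For a Banach space $\mathcal X$ of functions of $\alpha$ and $0\le r\le1$, let $\cA^l_r(\mathcal X)$ be the space of series $f=\sum f_ke^{ik\cdot\theta}$ with finite norm
\[
\sum_{k\in\Z^d}(1+|k|)^le^{r|k|}\|f_k\|_{\mathcal X}.
\]
We write $\cA_r=\cA_r^0$. The equation is measured in the algebra $\cK_r=\cA_r(B^1(K))$, with norm $|\cdot|_r$. The unknown belongs to
\[
\cZ_r=\{z\in\cA_r^2(B^1):\ z=0\text{ for }\alpha\notin I,\ \Re z\text{ odd},\ \Im z\text{ even}\},
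\]
with norm $\|\cdot\|_r$. Multiplication by $\mu$ is bounded from $\cK_r$ to $\cA_r(B_I)$.

The symbol of $L$ is $in(k)(\alpha-v_k)$ if $n(k)\ne0$, and $-ik\cdot c$ otherwise. By \eqref{sizes}, $(\alpha-v_k)^{-1}$ agrees on $K$ with a function supported in $I$ whose $C^2$ norm is at most polynomial in $|k|$. Together with \eqref{dioph}, this gives
\begin{equation}\label{cohom}
|L^{-1}f|_{r-\kappa}\le C_\ep\kappa^{-C}|f|_r\qquad\text{if }\langle f\rangle=0 .
\end{equation}
The inverses $L^{-1}$, $T^{-1}$ (on the range of $\Pi$) and $D^{-1}$ (on the range of $1-\Pi$) are taken mode by mode and have zero mean.

\subsection{The Biot--Savart law in the new coordinates}
Let $Z=Z_\lambda+z$, with $z\in\cZ_r$. In this subsection $\nabla=(D,\pa_\alpha)$. Put
\[
J=\Im(\bar Z_\xi Z_\alpha),\qquad A=\frac1J\begin{pmatrix}|Z_\alpha|^2&-\Re(\bar Z_\xi Z_\alpha)\\-\Re(\bar Z_\xi Z_\alpha)&|Z_\xi|^2\end{pmatrix},\qquad Q=A-\mathrm{Id}.
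\]
The Laplacian pulls back to $J^{-1}\dv A\nabla$. The matrix $Q$ is $O(\ep+\|z\|_r)$ in $\cA_r^1(B_I)$.

Let $G$ act on the $k$-th mode by convolution with $e^{-|n\alpha|}/(2|n|)$ if $n=n(k)\ne0$, and with $-|\alpha|/2$ if $n=0$. Let $\mathcal R=\nabla G\dv$, which for $n=0$ means $\mathcal R(f_1,f_2)=(0,-f_2)$. Define
\begin{equation}\label{green}
\cG=G+G\dv Q(1-\mathcal RQ)^{-1}\nabla G,\qquad\cF\rho=(A\nabla\cG\rho)_2,\qquad\cG^\perp=(1-\Pi)\cG(1-\Pi).
\end{equation}

\begin{lemma}\label{lemgreen}
Let $\ep$ and $\|z\|_r$ be small.
\begin{enumerate}
\item The operators
\[
\cG:\cA_r(B_I)\to\cK_r,\qquad D\cG,\ \cF:\cA^1_r(B_I)\to\cK_r,\qquad\cG^\perp:\cA_r(H^{-1}(\R))\to\cA_r(H^1(\R))
\]
are bounded and real analytic in $(z,\lambda)$, uniformly in $r$.
\item $\cG$ preserves reality and parity, and commutes with multiplication by functions of time. Moreover $\Pi\int\rho_1\cG\rho_2\,d\alpha=\Pi\int\rho_2\cG\rho_1\,d\alpha$.
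\item For real $\rho$, the velocity $u=u_1+iu_2$ induced by the vorticity $-(\rho/J)\circ Z^{-1}$ satisfies $\bar Z_\xi\,(u\circ Z)=(iD\cG-\cF)\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
On each mode, the entries of $\mathcal R$ are convolutions with measures of mass at most $2$. Hence the Neumann series for $(1-\mathcal RQ)^{-1}$ converges on $\cA_r(B)$, $\cA_r^1(B)$ and $\cA_r(L^2)$. This remains true when $\Re z$, $\Im z$ and $\lambda$ are complexified.

Uniformly in $k$, $\nabla G$ maps $B_I$ to $B$, and $G$ and $G\dv$ map $B_I$ to $B^1(K)$. For $n\ne0$, $\nabla G$ maps $H^{-1}$ to $L^2$, $G\dv$ maps $L^2$ to $H^1$, and $G$ maps $H^{-1}$ to $H^1$, again uniformly. By construction,
\[
\nabla\cG\rho=(1-\mathcal RQ)^{-1}\nabla G\rho,\qquad-\dv A\nabla\cG\rho=\rho .
\]
In particular $\pa_\alpha\cF\rho=-\rho-D(A\nabla\cG\rho)_1$. This proves (1).

Part (2) follows from \eqref{green}. Indeed $G$, $\mathcal R$ and $Q$ are symmetric on each circle, the diagonal entries of $Q$ are even, and its other entries are odd.

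For (3), the function $\psi=(\cG\rho)\circ Z^{-1}$ solves $\Delta\psi=-(\rho/J)\circ Z^{-1}$. Its gradient is bounded, and $\pa_y\psi$ has opposite limits at $y=\pm\infty$. By Liouville's theorem, it has the same gradient as the stream function in \eqref{euler}. Finally, $u=i(\psi_x+i\psi_y)$ and $\bar Z_\xi(\psi_x+i\psi_y)\circ Z=D\cG\rho+i\cF\rho$.
\end{proof}

\subsection{Regularity of the functional}
By Lemma \ref{lemgreen},
\[
E(Z,\lambda)=LZ-\Im Z+\bar Z_\xi^{-1}(\cF-iD\cG)(J\varpi_\lambda).
\]
So $(z,\lambda)\mapsto E(Z_\lambda+z,\lambda)$ is real analytic from a ball of $\cZ_r\times\R^d$ to $\cK_r$, with bounds uniform in $r$. It vanishes at $z=0$ and commutes with translations in $\theta$. Its real part is even and its imaginary part is odd. We divide out the trivial branch and set
\begin{equation}\label{resc}
\cE(\delta,z,\lambda)=\frac1\delta E(Z_\lambda+\delta z,\lambda)=\int_0^1d_ZE(Z_\lambda+t\delta z,\lambda)z\,dt .
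\end{equation}
For $z$ in a bounded set and $|\delta|$ small, $\cE$ and its derivatives of order at most two in $(\delta,z,\lambda)$ are bounded uniformly in $r$. This gives hypothesis (1) of Lemma \ref{newton}.

\section{Analysis of the linear part}\label{s:linear}

\subsection{Decomposition of the linear operator}
We split a variation $\hat z$ of $Z$ into its real tangential and normal components:
\begin{equation}\label{frame}
\hat z=Z_\xi\Big(a+\frac{ih}{|Z_\xi|^2}\Big),\qquad h=\Im(\bar Z_\xi\hat z).
\end{equation}

\begin{lemma}\label{lin}
Let $\chi=q+2\Im(LZ_\xi/Z_\xi)$ and $\cN h=Lh+D\cG\mu h$. Then
\begin{equation}\label{dE}
\bar Z_\xi\,d_ZE\,\hat z=\big(|Z_\xi|^2La-\chi h-\cF\mu h\big)+i\,\cN h+\overline{\hat z}\,DE .
\end{equation}
\end{lemma}

\begin{proof}
We work on one circle. For a test function $\Phi$ we have $\int\omega\Phi=-\int\varpi\,\Phi(Z)J\,d\xi\,d\alpha$. The variation of $\Phi(Z)J$ is $\pa_\xi\big(\Phi(Z)\Im(\overline{\hat z}Z_\alpha)\big)+\pa_\alpha\big(\Phi(Z)h\big)$. So the variation of the vorticity is
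\begin{equation}\label{varomega}
\dot\omega=(\mu h/J)\circ Z^{-1}.
\end{equation}
The difference quotients of $\omega$ are uniformly bounded and have a common compact support. Hence those of $V$ converge locally uniformly. By Lemma \ref{lemgreen}, their limit satisfies $\bar Z_\xi(\dot V\circ Z)=(\cF-iD\cG)\mu h$.

We have $d_ZE\,\hat z=L\hat z-dV(\hat z)-\dot V\circ Z$. Since $V$ is divergence free with vorticity $-q$, we can write $dV(\hat z)=-\frac i2q\hat z+S\overline{\hat z}$ for some function $S$. Applying $D$ to the definition of $E$ gives $S\bar Z_\xi=LZ_\xi+\frac i2qZ_\xi-DE$. With $\hat z=Z_\xi\zeta$, it follows that
\[
L\hat z-dV(\hat z)=Z_\xi L\zeta+(\zeta-\bar\zeta)\big(LZ_\xi+\tfrac i2qZ_\xi\big)+\bar\zeta\,DE .
\]
Multiplying by $\bar Z_\xi$ and inserting $\zeta=a+ih/|Z_\xi|^2$ gives \eqref{dE}.
\end{proof}

\subsection{The kernel and the transversality property}
At $Z=Z_\lambda$ we have $A=\operatorname{diag}(1/q,q)$. So $\cG$ acts on the modes with $n(k)=n\ne0$ as a symmetric operator $\cG_n=\cG_{-n}$. Let $\cV_v$ be multiplication by $\mu/(\alpha-v)$. On the $k$-th mode, the equation $\cN h=0$ becomes $(1+\cV_{v_k}\cG_n)\mu h=0$, which is Rayleigh's equation.

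\begin{proposition}\label{spec}
For small $\ep$ there is $\lambda^0=\one+O(\sqrt\ep)$ such that the following holds at $\lambda=\lambda^0$.
\begin{enumerate}
\item The operators $\cV_v:H^1\to H^{-1}$, $v\in\cS$, are uniformly bounded.
\item For each $w>0$, the operators $1+\cV_v\cG_n$ have uniformly bounded inverses on $H^{-1}$. Here $v\in\cS$ and $n\neq0$, and we exclude the pairs with $|n|=1$ and $\min_j|v-c_j|\le w$.
\item The operator $1+\cV_{c_j}\cG_1$ is Fredholm of index zero. Its kernel is spanned by $\mu\phi_j$, where $\phi_j\in B^1$ is real and supported in $I$, and
\begin{equation}\label{eig}
(\alpha-c_j)\phi_j+\cG_1\mu\phi_j=0\quad\text{on }K .
\end{equation}
Moreover $\Lambda_j:=\int\mu\phi_j^2\ne0$, and $\int\mu\phi_i\phi_j=0$ for $i\ne j$.
\item The matrix $\Gamma_{ji}=\int\mu\phi_j\,[\pa_{\lambda_i}(\cG_1\mu)]\phi_j$ is invertible.
\end{enumerate}
\end{proposition}

\begin{proof}
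In this proof the $O(\cdot)$ terms are uniform in $\ep$, $v$ and $n$, and $\dd_v$ is the Dirac mass at $v$. By \eqref{green}, $\cG_n=G+O(\ep)$ from $H^{-1}$ to $H^1$, also for complex $\lambda$. For $f,g\in H^1$ we have
\begin{equation}\label{holder}
|(fg)(\alpha)-(fg)(v)|\le C|\alpha-v|^{1/2}\|f\|_{H^1}\|g\|_{H^1}.
\end{equation}
Also $\int_K|\alpha-v|^{-1/2}d\alpha\le C\sqrt\ep$. Hence, for $v\in\cS$,
\[
\int g\,\cV_vf=-H\mu(v)f(v)g(v)+O(\sqrt\ep)\|f\|_{H^1}\|g\|_{H^1}.
\]
If $c_j$ is the center closest to $v$, then $H\mu(v)=\lambda_jHm_j((v-c_j)/\ep)+O(\ep)$. So \eqref{m3} gives (1).

It also follows that $1+\cV_v\cG_n$ differs by $O(\sqrt\ep)$ from the operator $\rho\mapsto\rho-H\mu(v)(G\rho)(v)\dd_v$. This is a bounded rank one perturbation of the identity, with determinant $1-H\mu(v)/(2|n|)$. If $\lambda=\one+O(\sqrt\ep)$, then \eqref{m3} gives (2) whenever $|n|\ge2$ or $\min_j|v-c_j|>\ep$.

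Now let $v=c_j+\ep\zeta$, with $\zeta$ complex and $|\zeta|<3/2$. Put $g_j=\frac12e^{-|\alpha-c_j|}$. By \eqref{m1} and by \eqref{holder} at the point $c_j$,
\[
(1+\cV_v\cG_1)\rho=\mathcal U_j\rho-\lambda_jHm_j(\zeta)\Big(\int\rho g_j\Big)\dd_{c_j},
\]
where $\mathcal U_j=1+O(\sqrt\ep)$ is holomorphic in $(\zeta,\lambda)$. This operator has index zero. It is invertible exactly when
\[
\Delta_j(\zeta,\lambda):=1-\lambda_jHm_j(\zeta)\int g_j\,\mathcal U_j^{-1}\dd_{c_j}=1-\tfrac12\lambda_jHm_j(\zeta)+O(\sqrt\ep)
\]
does not vanish. The function $\Delta_j$ is real for real arguments, and by Cauchy's estimates the error is also small in $C^1$. By \eqref{m2} and the inverse function theorem, there is a real $\lambda^0=\one+O(\sqrt\ep)$ with $\Delta_j(0,\lambda^0)=0$ for all $j$. Moreover $\Delta_j(\cdot,\lambda^0)$ is strictly monotone on $[-1,1]$. Compactness gives the rest of (2).

The kernel at $v=c_j$ is spanned by $\rho_j=\mathcal U_j^{-1}\dd_{c_j}$. Put $U_j=\cG_1\rho_j$, which equals $g_j+O(\sqrt\ep)$ in $H^1$. Then $\rho_j=\mu\phi_j$ with $\phi_j=-U_j/(\alpha-c_j)$ on $K$. So $\rho_j\in B_I$, and $\phi_j\in B^1(K)$ by Lemma \ref{lemgreen}. We extend $\phi_j$ with support in $I$. The orthogonality follows from \eqref{eig}, since $\cG_1$ is symmetric and $c_i\neq c_j$. By \eqref{holder},
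\[
\ep\Lambda_j=-\tfrac14(Hm_j)'(0)+O(\sqrt\ep)\neq0 .
\]
Finally, $\pa_{\lambda_i}\cG_1=O(\ep)$ and $\|\rho_j\|_{H^{-1}}\le C$. Therefore
\[
\Gamma_{ji}=-\int m_i\Big(\frac{\alpha-c_i}\ep\Big)\frac{U_j^2}{\alpha-c_j}\,d\alpha+O(\ep),
\]
and $\Gamma=\frac12\mathrm{Id}+O(\sqrt\ep)$.
\end{proof}

From now on $\ep$ is fixed, and constants may depend on it. Define
\[
z^0=\sum_j\big(a_j\sin\theta_j+i\phi_j\cos\theta_j\big)\in\cZ_1,\qquad(\alpha-c_j)a_j=q\phi_j+q(\cG_1\mu\phi_j)'\ \text{ on }K,
\]
with $a_j\in B^1$ real and supported in $I$. By \eqref{dE} and \eqref{eig}, $\cE(0,z^0,\lambda^0)=0$. Hence
\begin{equation}\label{initial}
|\cE(\delta,z^0,\lambda^0)|_1\le C\delta .
\end{equation}

We also need the bordered operators
\begin{equation}\label{block}
(\rho,t)\mapsto\Big((1+\cV_v\cG_1)\rho-t\cV_v\phi_j,\ \int\rho\phi_j\Big)\qquad\text{on }H^{-1}\times\mathbb C .
\end{equation}
At $v=c_j$ this operator has index zero, and it is injective. Indeed, for an element of its kernel, pairing the first component with $\cG_1\mu\phi_j$ gives $t\Lambda_j=0$. Then $\rho$ is a multiple of $\mu\phi_j$, and the second component gives $\rho=0$. We fix $w\in(0,\ep)$ so small that \eqref{block} is uniformly invertible for $|v-c_j|\le w$. Note that $2w<|c_i-c_j|$ for $i\ne j$. Let $P$ be the projection onto the modes with $n(k)=0$ and $|k\cdot c|\le w$.

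\subsection{The equation for the normal component}
In the rest of this section $\frac12\le r\le1$, $\delta>0$, $Z=Z_\lambda+\delta z$ and $\cE=\cE(\delta,z,\lambda)$. We assume that
\[
\nu:=\delta+\|z-z^0\|_r+|\lambda-\lambda^0|
\]
is small. We call $(0,z^0,\lambda^0)$ the \emph{base point}. The notation $f=\cO(t)$ means that $|f|_{r-\kappa}\le C\kappa^{-C}t$ for all $0<\kappa<r$, with $C$ independent of $r,\delta,z,\lambda$. This relation is preserved by derivatives in $\theta$, by $L$, $L^{-1}$, $T^{-1}$, $D^{-1}$, $\cG\mu$ and $\cF\mu$, and by multiplication by $\cO(1)$ functions.

Translations in $\theta$ produce an approximate kernel of $\cN$. Set
\[
h_j=(1-\Pi)\Im(\bar Z_\xi\,\pa_{\theta_j}z),\qquad f_j=D^{-1}h_j,\qquad R_j=\cN h_j,\qquad\{f,g\}=\Pi\int\mu fg\,d\alpha .
\]
The function $h_j$ is odd, $f_j$ is even, and $\Pi R_j=0$. In $\cA_r(B^1)$ and in $\cA_r(H^1)$, $h_j$ and $f_j$ differ by $O(\nu)$ from their values at the base point,
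\[
h_j^0=-\phi_j\sin\theta_j,\qquad f_j^0=\phi_j\cos\theta_j .
\]

\begin{lemma}\label{iso}
For every $h\in\cK_{r'}$, $0<r'\le r$,
\begin{equation}\label{pair}
T\{h,f_j\}=\{\cN h,f_j\}+\{\Pi h,\cG\mu h_j\}+\{h,D^{-1}R_j\}.
\end{equation}
Moreover $R_j=\cO(|\cE|_r)$ and $\{h_i,f_j\}=\cO(|\cE|_r)$.
\end{lemma}

\begin{proof}
Since $\Pi D=0$, we have $T\{h,f_j\}=\{Lh,f_j\}+\{h,Lf_j\}$. Integration by parts gives
\[
\{Lh,f_j\}=\{\cN h,f_j\}+\{\cG\mu h,h_j\}.
\]
Also $Lf_j=D^{-1}R_j-(1-\Pi)\cG\mu h_j$. By Lemma \ref{lemgreen}, $\{\cG\mu h,h_j\}=\{h,\cG\mu h_j\}$, and \eqref{pair} follows.

Translation invariance gives $d_ZE\,\pa_{\theta_j}z=\pa_{\theta_j}\cE$. By \eqref{dE}, the odd function $\tilde h_j=\Im(\bar Z_\xi\pa_{\theta_j}z)$ satisfies $\cN\tilde h_j=\cO(|\cE|_r)$. Since $\Pi\cN=T\Pi$ and $\langle\tilde h_j\rangle=0$, we get $\Pi\tilde h_j=\cO(|\cE|_r)$. Hence $R_j=\cO(|\cE|_r)$.

Finally, \eqref{pair} with $h=h_i$ gives $T\{h_i,f_j\}=\cO(|\cE|_r)$. The function $\{h_i,f_j\}$ is odd, so it has zero mean and we can apply $T^{-1}$.
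\end{proof}

\begin{proposition}\label{normal}
There is a linear map which sends a real odd $g\in\cK_r$ and a real $\bar h\in B^1(K)$ to a real even function $h$ with $\langle h\rangle=\bar h$ and a vector $\bar\ell\in\R^d$. With $t=|g|_r+\|\bar h\|_{B^1(K)}$, it satisfies
\begin{equation}\label{normaleq}
h=\cO(t),\qquad\cN h=g+\sum_j\bar\ell_jh_j+\cO(t|\cE|_r).
\end{equation}
The map is also defined at the base point. As an operator $\cK_{1/2}\times B^1(K)\to\cK_{1/4}\times\R^d$, it differs from its value there by $O(\nu)$.

At the base point, if $g=\sum_jg_j(\alpha)\sin\theta_j$, then $h-\bar h$ contains only the modes $\pm e_j$, and $\Lambda_j\bar\ell_j=\int\mu\phi_jg_j$.
\end{proposition}

\begin{proof}
\emph{Step 1: a bordered system.} Let $\cV$ act on the $k$-th mode as $\cV_{v_k}$, for $n(k)\neq0$. By Proposition \ref{spec}(1), it is bounded from $\cA_{r'}(H^1)$ to $\cA_{r'}(H^{-1})$, with no loss in $r'$. Consider $\rho\in(1-\Pi)\cA_{r'}(H^{-1})$ and functions of time $\ell_j,\sigma_j\in P\cA_{r'}(\mathbb C)$, and define
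\[
\mathcal B(\rho,\ell,\sigma)=\Big(\rho+\cV\cG^\perp\rho-\cV\sum_i(\ell_if_i+\sigma_ih_i^0),\ \ \Big(P\!\int\rho f_j\Big)_j,\ \ \Big(P\!\int\rho h_j^0\Big)_j\Big).
\]
We claim that $\mathcal B$ is invertible, uniformly in $0\le r'\le r$.

At the base point, $\mathcal B$ splits into blocks. The modes with $|n(k)|=1$ and $|v_k-c_j|\le w$ are exactly those of the form $k=\pm e_j+k'$, with $k'$ a mode kept by $P$. For such $k$, the $k$-th coefficient of $\sum_i(\ell_if_i^0+\sigma_ih_i^0)$ is $\frac12(\ell_{j,k'}\pm i\sigma_{j,k'})\phi_j$. Prescribing the $k'$-th coefficients of the two constraints with index $j$ amounts to prescribing $\int\rho_{\pm e_j+k'}\phi_j$. So these modes give copies of \eqref{block}. Every other mode gives an operator $1+\cV_{v_k}\cG_{n(k)}$ covered by Proposition \ref{spec}(2). This proves the claim at the base point. By Lemma \ref{lemgreen}, $\mathcal B$ differs from its value there by $O(\nu)$ in operator norm, and a Neumann series proves the claim.

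\emph{Step 2: a solution with counterterms.} Define
\begin{gather*}
h_*=\bar h+T^{-1}\Pi g,\qquad F=D^{-1}(1-\Pi)g-(1-\Pi)\cG\mu h_*,\\
b_j=T^{-1}P\big(\{g,f_j\}+\{h_*,\cG\mu h_j\}\big).
\end{gather*}
Each function to which we apply $T^{-1}$ is odd. So $h_*$, $F$ and $b_j$ are well defined, even and $\cO(t)$. Solve $\mathcal B(\rho,\ell,\sigma)=(\cV F,b,0)$. By uniqueness the solution is real, $\rho$ and $\ell$ are even, and $\sigma$ is odd. The first equation says that
\[
\rho=\cV\Psi,\qquad\Psi=F-\cG^\perp\rho+\sum_i(\ell_if_i+\sigma_ih_i^0).
\]
By \eqref{sizes}, $\cV_{v_k}$ maps $H^1$ to $B_I$ with norm at most polynomial in $|k|$. Hence $\rho$ is bounded by $C\kappa^{-C}t$ in $\cA_{r-\kappa}(B_I)$. Lemma \ref{lemgreen} then gives $\Psi=\cO(t)$.

Put $\tilde h=h_*+L^{-1}D\Psi=\cO(t)$. Then $\mu\tilde h=\mu h_*+\rho$. Since $Dh_i^0=-f_i^0$, we obtain
\begin{equation}\label{counter}
\cN\tilde h=g+\sum_i(\ell_ih_i-\sigma_if_i^0),\qquad\Pi\tilde h=h_*,\qquad P\{\tilde h,f_j\}=b_j .
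\end{equation}

\emph{Step 3: removal of the counterterms.} Insert \eqref{counter} into \eqref{pair} and apply $P$. By the choice of $b_j$ and Lemma \ref{iso},
\[
P\sum_i\sigma_i\{f_i^0,f_j\}=P\Big(\sum_i\ell_i\{h_i,f_j\}+\{\tilde h,D^{-1}R_j\}\Big)=\cO(t|\cE|_r).
\]
By Proposition \ref{spec}(3), the matrix $\{f_i^0,f_j\}$ equals $\frac12\operatorname{diag}(\Lambda_j)+O(\nu)$ in $\cA_r$. Since $P\sigma=\sigma$, it follows that $\sigma=\cO(t|\cE|_r)$.

For a function of time $a$ we have $\cN(ah_j)=(Ta)h_j+aR_j$. Therefore
\[
\bar\ell_j=\langle\ell_j\rangle,\qquad h=\tilde h-\sum_j\big(T^{-1}(\ell_j-\bar\ell_j)\big)h_j
\]
satisfy \eqref{normaleq}. The function $h$ is even and has mean $\bar h$.

\emph{Step 4: the base point.} The formulas for $(h,\bar\ell)$ make sense at the base point, and they do not depend on the radius in which they are estimated. Between the radii $\frac12$ and $\frac14$, they are finite sums and compositions of bounded operators. Each of these is within $O(\nu)$ of its value at the base point.

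Now take the base point and $g=\sum g_j\sin\theta_j$. Then $h_*=\bar h$, $F=D^{-1}g$ and $b=0$. So only the blocks with $k'=0$ are excited, $\ell$ is constant, and $\sigma=0$. The coefficient of $\sin\theta_j$ in $\cN h$ has the form $(\alpha-c_j+\cG_1\mu)f$, which is orthogonal to $\mu\phi_j$ by \eqref{eig}. By \eqref{counter} this coefficient equals $g_j-\bar\ell_j\phi_j$. This gives the formula for $\bar\ell_j$.
\end{proof}

\subsection{The approximate inverse}

\begin{proposition}\label{approx}
Let $\nu$ be small and $\frac12\le r-\kappa<r$. There are $\hat z\in\cZ_{r-\kappa}$ and $\hat\lambda\in\R^d$ with
\[
\|\hat z\|_{r-\kappa}+|\hat\lambda|\le C\kappa^{-C}|\cE|_r,\qquad|\cE+d_z\cE\,\hat z+d_\lambda\cE\,\hat\lambda|_{r-\kappa}\le C\kappa^{-C}|\cE|_r^2 .
\]
\end{proposition}

\begin{proof}
Given $(\hat\lambda,\bar h)\in\R^d\times B^1(K)$, put $\mathsf g=-\bar Z_\xi(\cE+d_\lambda\cE\,\hat\lambda)$. Let $(h,\bar\ell)$ be given by Proposition \ref{normal} for the data $(\Im\mathsf g,\bar h)$, and set
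\[
\Xi=|Z_\xi|^{-2}\big(\Re\mathsf g+\chi h+\cF\mu h\big).
\]
We choose $(\hat\lambda,\bar h)$ so that
\begin{equation}\label{outer}
\bar\ell=0,\qquad\langle\Xi\rangle=0 .
\end{equation}
This is an affine equation in $\R^d\times B^1(K)$, and it only involves $h$ as an element of $\cK_{1/4}$. So its constant term is bounded by $C|\cE|_r$, and its linear part is within $O(\nu)$ of the one at the base point.

Let us compute the latter. By \eqref{resc} and \eqref{dE}, at the base point
\[
-\Im\pa_{\lambda_i}\cE=\sum_j[\pa_{\lambda_i}(\cG_1\mu)]\phi_j\,\sin\theta_j,
\]
and $\Re\pa_{\lambda_i}\cE$ contains only the modes $\pm e_j$. By Proposition \ref{normal}, the linear part is
\[
(\hat\lambda,\bar h)\mapsto\Big(\operatorname{diag}(\Lambda_j)^{-1}\Gamma\hat\lambda,\ \ q\bar h-\tfrac12\sgn*(\mu\bar h)\Big).
\]
The first component is invertible by Proposition \ref{spec}(4). The second is $1+O(\ep)$ on bounded functions on $K$, so it is invertible there. If the right-hand side is in $B^1(K)$, the equation shows that $\bar h$ is Lipschitz. Then $\mu\bar h\in B_I$, and the equation gives $\bar h\in B^1(K)$, with the corresponding bound. Hence \eqref{outer} has a solution of size at most $C|\cE|_r$.

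For this solution, $h$ and $\Xi$ are even and $\cO(|\cE|_r)$. So $a=L^{-1}\Xi$ is odd and $\cO(|\cE|_r)$. Define $\hat z$ on $\T^d\times K$ by \eqref{frame}. We extend each Fourier coefficient to $\R$ with comparable norm, multiply by a fixed cutoff supported in $I$, and symmetrize. This gives $\hat z\in\cZ_{r-\kappa}$ with the stated bound. Since $d_z\cE=d_ZE$ and $E=\delta\cE$, formulas \eqref{dE} and \eqref{normaleq} give $\bar Z_\xi\,d_z\cE\,\hat z=\mathsf g+\cO(|\cE|_r^2)$.
\end{proof}

\section{Main theorem}\label{s:main}

We apply Lemma \ref{newton} to $\cE(\delta,\cdot,\cdot)$, with $\mathcal X_r=\cZ_r\times\R^d$, $\mathcal Y_r=\cK_r$ and $x^0=(z^0,\lambda^0)$. By \eqref{resc} and Proposition \ref{approx}, its hypotheses hold with constants independent of $\delta$. In view of \eqref{initial}, we obtain the following result.

\begin{theorem}\label{main}
For every small $\ep>0$ there is $\delta_0>0$ such that, for $0<\delta<\delta_0$, equation \eqref{E} has a solution $Z=Z_\lambda+\delta z$ with profile $\varpi_\lambda$ and
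\[
\|z-z^0\|_{1/2}+|\lambda-\lambda^0|\le C_\ep\delta .
\]
\end{theorem}

As explained in Section \ref{s:form}, this gives a solution $\omega=W(x\one-ct,y)$ of \eqref{euler}, with $W$ Lipschitz and compactly supported. The next two subsections complete the proof of Theorem \ref{thmA}.

\subsection{Distance to the Couette flow}
Here $C$ does not depend on $\ep$. For $f\in B_I$ and $|t|\le1$ we have $\|f(\cdot+t)-f\|_{L^2}^2\le2\|f\|_{L^\infty}[f]|t|^\beta$. Since $\beta>2(s-1)$, it follows that
\begin{equation}\label{emb}
\|f\|_{H^{s-1}(\R)}^2\le C\|f\|_{L^\infty}\big(\|f\|_{L^1}+[f]\big).
\end{equation}
By \eqref{levels},
\[
(\omega_x+i\omega_y)\circ Z=-i\mu Z_\xi/J=-i\mu q+O_\ep(\delta)\qquad\text{in }\cA_{1/2}(B_I).
\]
We apply \eqref{emb} to each mode and use \eqref{sizes}. At each time, this function of $(\xi,\alpha)$ has $H^{s-1}$ norm at most $C\ep^{(1-\beta)/2}+C_\ep\delta$. The map $Z$ and its inverse have Lipschitz constant at most $2$. As $0<s-1<1$, composition with them changes the Gagliardo norm by a bounded factor. Since also $\|\omega\|_{L^2}\le C\ep$, we conclude that
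\[
\sup_t\|\omega(t)\|_{H^s}\le C\ep^{(1-\beta)/2}+C_\ep\delta .
\]
This is less than $\epsilon_*$ if we choose first $\ep$ and then $\delta$ small.

\subsection{All the speeds are present}
By \eqref{dioph}, the only $k$ with $n(k)=1$ and $k\cdot c=c_j$ is $k=e_j$. Approximating $W$ uniformly by its Fej\'er means, and using that $W$ is even, we see that the limit in \eqref{bohr} is a nonzero multiple of
\[
\iint W(\vartheta,y)\Phi(y)\cos\vartheta_j\,d\vartheta\,dy=-\iint\varpi_\lambda(\alpha)\,\Phi(\Im Z)\cos(\theta_j+\delta\Re z)\,J\,d\theta\,d\alpha .
\]
The right-hand side is a smooth function of $(\delta z,\lambda)$ which vanishes when $\delta z=0$. By \eqref{varomega} and Theorem \ref{main}, it equals
\[
\frac{(2\pi)^d}2\,\delta\int\mu_{\lambda^0}\phi_j\,\Phi(Y_{\lambda^0})\,d\alpha+O_\ep(\delta^2).
\]
Since $\mu_{\lambda^0}\phi_j\ne0$, we can choose $\Phi$, independently of $\delta$, so that the integral does not vanish. This proves \eqref{bohr} for small $\delta$, and with it Theorem \ref{thmA}.\qed

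\section{Rigidity above the threshold}\label{s:rigid}

Let $s>3/2$ and $b=\min(s-1,\frac34)$. Then $\frac12<b<1$, $s\ge1+b\ge2-b$ and $s>2b$. The function
\[
\varphi(t)=\int_0^t(1+\sigma^2)^{-b}\,d\sigma
\]
is bounded. For a frequency $p=(n_p,\eta_p)\in\Z\times\R$, set
\[
M(p)=\varphi(\eta_p/n_p),\qquad\mathsf d(p)=(|n_p|/|p|)^b\qquad\text{if }n_p\ne0,
\]
and $M(p)=\mathsf d(p)=0$ if $n_p=0$. We use the same letters for the corresponding Fourier multipliers. Note that $M$ is even and $\mathsf d(p)^2=\varphi'(\eta_p/n_p)$. The next lemma is proved in the Appendix.

\begin{lemma}\label{tri}
For real $\omega\in L^1\cap H^s$ with velocity $u$,
\[
\Big|\int(u\cdot\nabla\omega)\,M\omega\Big|\le C_s\|\omega\|_{H^s}\|\mathsf d\omega\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\mathcal I(t)=\int\omega\,M\omega$. We have $u\in L^\infty$ and $\nabla\omega\in L^2$, uniformly in time. So $g(x,y,t)=\omega(x+ty,y,t)$ is Lipschitz in $t$ with values in $L^2$. With the unitary Fourier transform,
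\[
\mathcal I(t)=\sum_{n\ne0}\int\varphi(\eta/n-t)|\hat g(n,\eta,t)|^2\,d\eta .
\]
Hence $\mathcal I$ is Lipschitz. If $\epsilon_0\le1/(4C_s)$, Lemma \ref{tri} gives
\begin{equation}\label{mono}
\mathcal I'=-\|\mathsf d\omega\|_{L^2}^2-2\int(u\cdot\nabla\omega)M\omega\le-\tfrac12\|\mathsf d\omega\|_{L^2}^2 .
\end{equation}
Since $\mathcal I$ is bounded, there are times $t_l^\pm\to\pm\infty$ along which $\|\mathsf d\omega\|_{L^2}\to0$. For $n_p\ne0$ we have $\mathsf d(p)|p|^b\ge1$, so $|\mathcal I|\le C\|\mathsf d\omega\|_{L^2}\|\omega\|_{H^s}$. Thus $\mathcal I(t_l^\pm)\to0$. Integrating \eqref{mono} from $t_l^-$ to $t_l^+$ shows that $\mathsf d\omega\equiv0$. So $\omega$ does not depend on $x$, and then \eqref{euler} gives $\pa_t\omega=0$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{perf}]
Let $M=\|m_0\|_{L^\infty}$ and fix $a>\max\{4\tau_0,2d,d/(1-\beta)\}$. For a large integer $N_1$, put
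\[
N_{i+1}=N_i^{20},\qquad r_i=N_i^{-a},\qquad\varrho_i=r_i^{1/4}.
\]
If $N_1$ is large, the points of $S_{N_i}$ are $4\varrho_i$-separated, and
\begin{equation}\label{scales}
4Mr_i\,\#S_{N_i}\le\varrho_i^2,\qquad\sum_{l>i}2\varrho_l\le\tfrac12r_i^4,\qquad\sum_{l\ge1}3\varrho_l\le\min\{\eta,\tfrac12\}.
\end{equation}
For an open set $P$ write $P^{(t)}=\{z:\dist(z,\R\setminus P)>t\}$. Let $U(\zeta,t)=(\zeta-t,\zeta+t)$.

We construct step functions $m_i$ and open sets $P_i$ such that $|m_i|\le M$ and $m_i=0$ on $P_i$. Suppose that $m_{i-1}$ and $P_{i-1}$ are given. Call $\zeta\in S_{N_i}$ \emph{active} if $\zeta\notin P_{i-1}^{(\varrho_i)}$. For each active $\zeta$, replace $m_{i-1}$ on $U(\zeta,r_i)$ by
\[
t_\zeta\sgn(z-\zeta)\,1_{\{r_i^3<|z-\zeta|<r_i\}},\qquad t_\zeta=\frac1{4\log(1/r_i)}\int_{|z-\zeta|>r_i}\frac{m_{i-1}(z)}{\zeta-z}\,dz .
\]
Call the result $m_i$, and set
\[
P_i=P_{i-1}^{(2\varrho_i)}\cup\bigcup_{\zeta\in S_{N_i}}U(\zeta,r_i^4).
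\]
By \eqref{scales}, all the changes take place in $\{2\le|z|\le R+1\}$. So the integral in $t_\zeta$ is bounded by $2M\log((2R+2)/r_i)$, and $|t_\zeta|\le M$. Also $\|m_i-m_{i-1}\|_{L^1}\le\varrho_i^2$.

Let $z\in P_i$. There are two cases.
\begin{itemize}
\item Suppose that $z\in U(\zeta,r_i^4)$ with $\zeta$ active. If only the change at $\zeta$ were made, the transform would vanish at $\zeta$, by the choice of $t_\zeta$. Its derivative on $U(\zeta,r_i^4)$ would be at most $CMr_i^{-3}$. The other changes are at distance at least $\varrho_i/2$ from $z$. Hence $|Hm_i(z)|\le CMr_i+2\varrho_i\le3\varrho_i$.
\item Otherwise $z\in P_{i-1}$, and all the changes are at distance at least $\varrho_i/2$ from $z$. Hence $|Hm_i(z)-Hm_{i-1}(z)|\le2\varrho_i$.
\end{itemize}
In both cases $m_i=0$ near $z$. By induction and \eqref{scales}, the alternative in (3) holds for $m_i$ at every point of $P_i$.

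Let $m$ be the $L^1$ limit of the $m_i$. If $\zeta\in S_{N_i}$, then \eqref{scales} gives $U(\zeta,r_i^4/2)\subset P_l$ for all $l\ge i$. So $m$ vanishes on this interval and $Hm_l(\zeta)\to Hm(\zeta)$, which proves (3). It also proves (2), because $r_i^4\ge N^{-80a}$ when $N_{i-1}<N\le N_i$.

Each change increases the total variation by at most $6M$, so $\mathrm{TV}(m_i)\le CN_i^d$. From $\|f(\cdot+t)-f\|_{L^1}\le\min\{|t|\,\mathrm{TV}(f),2\|f\|_{L^1}\}$ we get
\[
[m_i-m_{i-1}]\le2\,\mathrm{TV}(m_i-m_{i-1})^\beta\|m_i-m_{i-1}\|_{L^1}^{1-\beta}\le CN_i^dr_i^{1-\beta}.
\]
The sum of these terms tends to zero as $N_1\to\infty$. This proves (1).
\end{proof}

\begin{proof}[Proof of Lemma \ref{tri}]
Both sides are continuous on $L^1\cap H^s$, so we may take $\omega$ in the Schwartz class. Up to a constant, the integral equals
\[
\int_{p+q+r=0}\frac{p\times q}{|p|^2}M(r)\,\hat\omega(p)\hat\omega(q)\hat\omega(r),
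\]
with a principal value at $p=0$. Since $p\times r=-p\times q$, we can symmetrize in $q$ and $r$. So it suffices to bound the integral of $|\hat\omega(p)\hat\omega(q)\hat\omega(r)|$ against
\[
\mathsf K=\frac{|p\times q|}{|p|^2}\,|M(q)-M(r)|
\]
on the set $|q|\le|r|$. Put $R=|r|$ and $N=\max\{|n_p|,|n_q|,|n_r|\}$. We may assume that $N\ge1$, since otherwise $\mathsf K=0$. Note that $N,|p|\le2R$. With $\langle x\rangle=1+|x|$, the function
\[
\mathsf k(x)=\langle x\rangle^{2b-1-s}+1_{\{n_x\ne0\}}|n_x|^{-b}|x|^{-1}
\]
belongs to $L^2(\Z\times\R)$. We will bound $\mathsf K$ by a sum of terms of the form
\begin{equation}\label{form}
C\,\mathsf k(x)\,\mathsf d(x_1)\mathsf d(x_2)\langle x_3\rangle^s,
\end{equation}
where $(x_1,x_2,x_3)$ is a permutation of $(p,q,r)$ and $x$ is one of the three frequencies. Multiplication by $\mathsf k$ maps $L^2$ to $L^1$, so Young's inequality then proves the lemma.

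\emph{Case 1: $|p|\le R/2$ and $|n_p|\le N/2$.} On the segment from $q$ to $q+p=-r$, the modulus is comparable to $R$ and the first coordinate has size comparable to $N$. Differentiating $M$ along this segment gives
\[
|M(q)-M(r)|\lesssim|p\times q|\,N^{-2}(N/R)^{2b}.
\]
Since $|p\times q|\le N|p|+|n_p|R$, we get
\[
\mathsf K\lesssim(N/R)^{2b}+(N/R)^{2b-2}n_p^2/|p|^2 .
\]
The first term is comparable to $\mathsf d(q)\mathsf d(r)$, and $\mathsf k(p)\langle p\rangle^s\ge1$. The second term is present only if $n_p\ne0$. Its quotient by $\mathsf d(p)\mathsf d(r)\langle q\rangle^s$ is
\[
\lesssim(|n_p|/N)^{2-b}|p|^{b-2}R^{2-b-s}\lesssim|p|^{-s}\lesssim\mathsf k(p).
\]

\emph{Case 2: $|p|\le R/2$ and $|n_p|>N/2$.} Here $\mathsf K\lesssim NR/|p|^2$. Both $q$ and $r$ have modulus comparable to $R$, and one of them, say $x_2$, has $|n_{x_2}|\ge N/4$. Therefore
\[
\frac{\mathsf K}{\mathsf d(p)\mathsf d(x_2)R^s}\lesssim N^{1-2b}|p|^{b-2}R^{1+b-s}\lesssim|p|^{2b-1-s}\lesssim\mathsf k(p).
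\]

\emph{Case 3: $|p|>R/2$ and $n_q=0$.} Here $|n_p|=|n_r|=N$ and $\mathsf K\lesssim N|q|/R^2$. Therefore
\[
\frac{\mathsf K}{\mathsf d(p)\mathsf d(r)\langle q\rangle^s}\lesssim N^{1-2b}R^{2b-2}\langle q\rangle^{1-s}\lesssim\mathsf k(q).
\]

\emph{Case 4: $|p|>R/2$ and $n_q\ne0$.} Here $\mathsf K\lesssim(N|q|+|n_q|R)/R^2$. Both $p$ and $r$ have modulus comparable to $R$, and one of them, say $x_2$, has $|n_{x_2}|\ge N/2$. Therefore
\begin{align*}
\frac{\mathsf K}{\mathsf d(q)\mathsf d(x_2)R^s}&\lesssim N^{1-b}|n_q|^{-b}|q|^{1+b}R^{b-2-s}+|n_q|^{1-b}N^{-b}|q|^bR^{b-1-s}\\
&\lesssim|n_q|^{-b}|q|^{b-s}+|q|^{2b-1-s}\lesssim\mathsf k(q).
\end{align*}
This establishes the bound \eqref{form} in all cases.
\end{proof}

\end{document}
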